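# Fredenhagen's conjecture for the massive double cone: the mass correction is bounded but not pseudodifferential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fredenhagen's conjecture states that the vacuum modular generator of a double cone for the massive free scalar field differs from the massless one by a pseudodifferential operator of order zero. We decide this for the generator acting on Cauchy data, for every mass and every space dimension $d\ge2$. The assertion about the order is true: the difference is a bounded operator, with norm comparable to $m$ for bounded $m$. The pseudodifferential assertion is false: on no open subset of the ball is the massive generator pseudodifferential of type $(1,0)$, or of any type $(\rho,\delta)$ with $\rho>1/2$. We also compute the difference modulo compact operators at each angular momentum, and prove boundedness for the Dirac field.

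## 1. The problem and the results

### Setting

Let $d\ge2$, let $B\subset\mathbb R^d$ be the unit ball, and put $r=|x|$ and $\mu_m=(-\nabla^2+m^2)^{1/2}$. Other radii follow by scaling. For complex Cauchy data $\Phi=(f,g)\in C_c^\infty(B)^2$ set
$$j_\pm\Phi=\mu_m^{1/2}f\pm i\mu_m^{-1/2}g,\qquad q^m_\pm(\Phi)=\|j_\pm\Phi\|^2_{L^2},\qquad q^m=q_+^m+q_-^m .$$
The forms $q^m$, $m\ge0$, are equivalent, because the data are supported in $B$ and $|p|^{-1}$ is locally integrable. Let $\mathcal E\subset H^{1/2}\oplus H^{-1/2}$ be the common completion, with $\|\Phi\|^2=q^0(\Phi)$.

The closure of the image of the real data under $j_+$ is the standard subspace of the double cone over $B$. Its modular operator $\Delta_m$ second quantizes to that of the local von Neumann algebra. Its Tomita operator sends $j_+\Phi$ to $\overline{j_-\Phi}$. Thus $j_+$ identifies $(\mathcal E,q^m)$ with $\operatorname{dom}\Delta_m^{1/2}$ in the graph norm, and $\Delta_m^{is}$ becomes a group $e^{-isK_m}$ on $\mathcal E$. If $T_\pm$ represent $q_\pm^m$ in the inner product $q^m$, then
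$$T_\pm=(1+e^{\mp K_m})^{-1},\qquad K_m=\log T_+-\log T_- .\tag{1}$$

The map $(f,g)\mapsto(-f,g)$ exchanges $q^m_+$ and $q^m_-$. Hence $K_m$ has the form
$$K_m(f,g)=i(M_mg,\,-L_mf).$$

We use the massless solution of Hislop–Longo [1], in the form given by Longo–Morsella [2]. The group $e^{-isK_0}$ acts by conformal transformations of the double cone. It therefore preserves $C_c^\infty(B)^2$, which is a core for all powers of $K_0$. On this core,
$$M_0=\pi(1-r^2),\qquad L_0=\pi\big(-\nabla\cdot(1-r^2)\nabla+d-1\big)=\mu_0M_0\mu_0 .\tag{2}$$

### Previous work

Fredenhagen's conjecture, as recorded in [4], says that $K_m-K_0$ is a pseudodifferential operator of order zero. Schroer–Wiesbrock [5] and Saffary [6] conjectured more generally that the massive generator is pseudodifferential, with the massless one as its principal part. The best results I know of are these.

* Figliolini and Guido [7] gave an operator formula for the modular operator and proved continuity in $m$ in the strong resolvent sense.
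* Hollands, Longo and Morsella [8] proved, in our normalization, $0\le M_m\le2\pi$ and $0\le L_m\le2\pi\mu_m^2$. These bounds are of the same order as $K_0$ itself.
* Numerical work of Bostelmann, Cadamuro and Minz [9] suggests that $M_m$ is close to a multiplication operator, but depends on mass and angular momentum.
* Mass independence of the leading local term was argued in [10]. Small-mass expansions for fermions in $d=1$ appear in [10, 11].
* For $d=1$, Arias and Fondevila [12] recently constructed the eigenfunctions at arbitrary mass. Their high-frequency expansion is formal, without uniform remainder bounds.

The preprint [4] announced a version of the conjecture with symbols of type $(1,1)$. It rests on the assertion that the vacuum induces a mass-independent state on the lower light cone. That assertion fails. If $\mathcal W_m$ is the two-point function and $u,u'$ are affine parameters on distinct generators, then $\partial_u\partial_{u'}(uu'\mathcal W_m)$ vanishes for $m=0$ but not for $m>0$. The later papers [8, 9] treat the massive problem as open.

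### New results

Write $V=K_m-K_0$, and let $\mathcal E_\ell$ be the subspace of angular momentum $\ell$.

**Theorem 1.** For every $m_0>0$ there is $C$ such that, for $0<m\le m_0$, we have $\operatorname{dom}K_m=\operatorname{dom}K_0$, and $V$ extends to a bounded operator on $\mathcal E$ with
$$\pi m\le\|V\|\le Cm .$$

In particular $M_m-M_0$ gains a full derivative, from $H^{-1/2}$ to $H^{1/2}$. Duhamel's formula gives $\|e^{-isK_m}-e^{-isK_0}\|\le Cm|s|$.

**Theorem 2.** Fix $m>0$.

(a) On each $\mathcal E_\ell$, the operator $V-\pi m(1-r^2)\tanh(K_0/2)$ is compact.

(b) If $\ell\to\infty$, $\lambda_1/\ell\to\infty$ and $\lambda_2/\ell^2\to0$, with $\lambda_1\le\lambda_2$, then the norm of $V\,1_{[\lambda_1,\lambda_2]}(|K_0|)$ on $\mathcal E_\ell$ tends to zero.

**Theorem 3.** Let $m>0$, $\frac12<\rho\le1$ and $0\le\delta\le1$. There is no nonempty open subset of $B$ on which $M_m$ is a pseudodifferential operator of type $(\rho,\delta)$, of any order. Nor is $M_m$ a multiplication operator.

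The excluded classes contain the classical operators and all Hörmander classes with $1-\rho\le\delta<\rho$. We make no claim about types $\rho\le\frac12$, and we do not give a closed formula for $K_m$. Section 7 proves boundedness for the Dirac field.

### Method

The starting point is the idea of La Piana and Morsella [3], which follows [2]: work on Cauchy data, where the local space does not depend on the mass and the massless generator is an explicit differential operator. We encode each partial wave of the data as one entire function of the energy. The mass then only changes a weight, and the massive weight lies between two translates of the massless one.

Comparison of modular operators through operator monotonicity goes back to [13]. A related partial wave decomposition of the massless field appears in [14].

### Conventions and standard facts

Inner products are antilinear in the first variable, and $x_+^0$ means $1_{x>0}$. We write $X\equiv Y$ if $X,Y$ have the same domain and $X-Y$ extends to a compact operator. In Sections 2, 3 and 5, a constant $C$ without subscript is independent of the angular momentum.

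Fix $\theta=1/16$. For bounded, positive, injective $X,Y$ we use the operator monotonicity of $\log x$ and of $x^s$, $0<s\le1$, and the following facts.

* **(Heinz)** If $Z^*XZ\le Y$, then $\|X^\theta ZF\|\le\|Z\|^{1-2\theta}\|Y^\theta F\|$.
* **(Comparison)** If $\|Y^\theta F\|\le c\|X^\theta F\|$ for all $F$, then $\|X^{-\theta}Y^\theta\|\le c$ and $\log Y\le\log X+\theta^{-1}\log c$ as forms. If such bounds hold in both directions, the logarithms have the same domain and a bounded difference.

We also use Hardy's inequality
$$\int_0^\infty|u'|^2x^\alpha dx\ge\tfrac{(\alpha-1)^2}4\int_0^\infty|u|^2x^{\alpha-2}dx .$$
It holds for Schwartz $u$ if $\alpha>1$, or if $\alpha\ge0$ and $u(0)=0$.

## 2. Cauchy data as entire functions

Let $\mathcal D$ be the space of Fourier transforms of functions in $C_c^\infty(-1,1)$. For an integer $n\ge1$ put $w_0(\omega)=|\omega|^{n-1}$, and let $\mathcal P_n$ be the closure of $\mathcal D$ in $L^2(\mathbb R,w_0\,d\omega)$.

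Decompose $\mathcal E$ along an orthonormal basis of spherical harmonics. The resulting sectors are orthogonal for all the forms $q_\pm^m$. In the sector of a homogeneous harmonic polynomial $Y_\ell$, the unitary Fourier transforms of the data are
$$\hat f(p)=Y_\ell(p)\varphi(|p|^2),\qquad \hat g(p)=Y_\ell(p)\gamma(|p|^2).$$
Set
$$n=2\ell+d-1,\qquad F_m(\omega)=\omega\varphi(\omega^2-m^2)+i\gamma(\omega^2-m^2).$$
By the Paley–Wiener theorem, $\Phi\mapsto F_m$ is a bijection from the test data in this sector onto $\mathcal D$. The substitution $\omega^2=|p|^2+m^2$ gives
$$q_\pm^m(\Phi)=\int_{\pm\omega>0}|F_m|^2w_m\,d\omega,\qquad w_m=(\omega^2-m^2)_+^{(n-1)/2}.\tag{3}$$

We identify the sector isometrically with $\mathcal P_n$ through $F=F_0$. Multiplication by $1-r^2$ becomes $1+\nabla_p^2$, which acts on $\varphi(z)$ and $\gamma(z)$ as $1+4z\partial_z^2+(2n+2)\partial_z$. Thus (2) becomes
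$$K_0=\pi A,\qquad A=\omega(1+\partial^2)+n\partial,\qquad \partial=d/d\omega,\tag{4}$$
on the core $\mathcal D$. Every $n\ge1$ occurs, for instance with $\ell=0$ and $d=n+1$.

For a weight $v$ define the operator $[v]$ on $\mathcal P_n$ by $\langle F,[v]F\rangle=\int|F|^2v$. Put
$$T=[w_01_{\omega<0}]=(1+e^{K_0})^{-1},\qquad P_k=1_{(-\infty,k]}(K_0),$$
$$\Pi F(\omega)=F(-\omega),\qquad \Gamma F=\frac{F-\Pi F}{2\omega},\qquad N=\tfrac12(\Gamma\partial+\partial\Gamma).$$
Then $\Pi K_0\Pi=-K_0$. The operator $N$ replaces $(\varphi,\gamma)$ by $(\varphi',\gamma')$.

**Lemma 4.**

(a) $\|\partial\|\le1$ and $\|\Gamma\|\le2/n$. If $n\ge3$, then $\|F/\omega\|\le6\|F\|/n$.

(b) Elements of $\mathcal P_n$ are entire, with $|F(z)|\le C_ne^{|z|}\|F\|$. If $v$ is locally bounded and $v/w_0\to0$ at infinity, then $[v]$ is compact. The operators $\partial+\partial^*$ and $\Gamma$ are compact.

(c) $N$ and $[K_0,N]$ are compact, with norms at most $C/n$.

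*Proof.* (a) Let $F\in\mathcal D$. If $F$ is even, consider $F(|p|)$ on $\mathbb R^n$. If $F$ is odd, consider $F(|p|)p/|p|$. By Paley–Wiener, either function is the Fourier transform of a function supported in the unit ball. So the $L^2$ norm of its gradient is at most its own norm. This gives $\|F'\|\le\|F\|$ for even $F$, and
$$\|F'\|^2+(n-1)\|F/\omega\|^2\le\|F\|^2$$
for odd $F$. Even and odd functions are orthogonal, so $\|\partial\|\le1$. Hardy's inequality with $\alpha=n-1$ gives the other claims, since $(n-2)^2/4+n-1=n^2/4$.

(b) Taylor's formula gives $\|F(\cdot+z)\|\le e^{|z|}\|F\|$. Sobolev's inequality on $[1,2]$ then gives the pointwise bound. By Montel's theorem, weakly null sequences converge to zero locally uniformly. This proves the compactness of $[v]$, and in particular of $\partial+\partial^*=-[w_0']$. It also proves the compactness of $\Gamma$, because $\omega\Gamma$ is bounded.

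(c) We have $\omega N=\frac12(\partial-\Gamma)$. Direct computation gives
$$[N,A]F=\begin{cases}4\omega N^2F,&F\text{ even},\\ \Gamma F+8\omega N^2F+(2n+6)\Gamma NF,&F\text{ odd}.\end{cases}$$
Now apply (a) and (b). ∎

By Taylor's formula, $F_m=UF$ with $U=e^{-m^2N}$. By (c), $U^{\pm1}$ preserve $\operatorname{dom}K_0$, and for $m\le m_0$,
$$U^{\pm1}-1\ \text{ and }\ [K_0,U]\ \text{ are compact, with norms at most }Cm^2/n.\tag{5}$$
We also record that multiplication of the Cauchy data by $1-r^2$ acts on $\mathcal P_n$ as
$$1+\partial^2+2N(n-1+\Pi)\equiv1+\partial^2.\tag{6}$$

## 3. Boundedness

For real $c$ let $\tau_c=e^{-c\partial}$, so that $\tau_cF(\omega)=F(\omega-c)$ and $\|\tau_c\|\le e^{|c|}$. From (4),
$$\tau_c^{-1}K_0\tau_c=K_0+\pi c(1+\partial^2).\tag{7}$$
Put
$$T_c=\tau_c^*T\tau_c=[(-\omega-c)_+^{n-1}],\qquad W_c=\log T-\log T_c .$$

**Lemma 5.** For $|s|\le1/8$, both $T^{-s}\tau_cT^s$ and $T^{-s}\tau_c^*T^s$ have norm at most $e^{4|c|}$. Moreover
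$$e^{-5|c|}\|T^\theta F\|\le\|T_c^\theta F\|\le e^{5|c|}\|T^\theta F\|,\qquad\|W_c\|\le80|c|.$$

*Proof.* Since $[A,\partial]=-(1+\partial^2)$, we have $\operatorname{ad}_A^j(\partial)=(-1)^jp_j(\partial)$, where $p_0(x)=x$ and $p_{j+1}=(1+x^2)p_j'$. These polynomials have nonnegative coefficients. Hence
$$\|\operatorname{ad}_A^j(\partial)\|\le p_j(1)=\tan^{(j)}(\pi/4).$$
So $y\mapsto e^{iyK_0}\partial e^{-iyK_0}$ extends analytically to $|\operatorname{Im}y|<1/4$, with norm at most $\tan(\pi/4+\pi|\operatorname{Im}y|)$. Since $\tan(3\pi/8)<3$,
$$\|e^{sK_0}\partial F\|\le3\|e^{sK_0}F\|\qquad(|s|\le1/8),$$
and likewise for $\partial^*$.

For $0\le s\le1/8$ we have $\max(1,e^{2sK_0})\le T^{-2s}\le1+e^{2sK_0}$. Therefore $\|T^{-s}\partial F\|^2\le10\|T^{-s}F\|^2$, and likewise for $\partial^*$. Exponentiating proves the first claim for $s\ge0$. Taking adjoints proves it for $s\le0$.

By Heinz's inequality in both directions, $\|T_c^\theta F\|$ and $\|T^\theta\tau_cF\|$ agree within a factor $e^{|c|}$. This gives the two-sided bound. Comparison gives the bound on $W_c$. ∎

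**Proposition 6.** Let $0<a\le a_0$, and suppose that
$$(|\omega|-a)_+^{n-1}\le w\le w_0,\qquad w_0-w\le na^2\omega^{-2}w_0.\tag{8}$$
Then $\int|F|^2w\ge\|F\|^2/C$. Define $K_w$ by (1) from the forms $\int_{\pm\omega>0}|F|^2w$. Then $\operatorname{dom}K_w=\operatorname{dom}K_0$ and $\|K_w-K_0\|\le Ca$. The constant $C$ depends only on $a_0$.

*Proof.* Put $G=[w]$, $E=G-1$ and $S=[w1_{\omega<0}]$. The operator $E$ is compact by Lemma 4.

*Step 1: the change of inner product.* We claim that
$$\int|\omega|^j|F|^2(w_0-w)\le Can^{j-1}\|F\|^2,\qquad j=0,1,2.$$
For $j=2$ this follows from (8). For $j=0$ and $n\ge3$, use Lemma 4(a). For $j=0$ and $n\le2$, use (8) on $|\omega|>1$. On $|\omega|\le1$, use Lemma 4(b) and $\int\min(1,2a^2/\omega^2)\,d\omega\le Ca$. The case $j=1$ follows by Cauchy–Schwarz.

For $F\in\mathcal D$ and $j\le2$, (4) gives $K_0^jF=\sum_{i\le j}\omega^iF_i$, with $F_i\in\mathcal D$ and $\|F_i\|\le Cn^{j-i}\|F\|$. By the claim and Cauchy–Schwarz,
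$$\|EK_0^j\|=\|K_0^jE\|\le Can^{j-1},\qquad j=0,1,2.\tag{9}$$

In particular $G\ge1/2$ for large $n$. For each of the finitely many remaining $n$, we have $G\ge[(|\omega|-a_0)_+^{n-1}]$. This last operator is injective by analyticity and is a compact perturbation of $1$, so it is invertible. Thus $G\ge1/C$.

*Step 2: the two translates.* By (8),
$$T_a\le S\le T .$$
Put $W=\log T-\log S$. Monotonicity and Lemma 5 show that the two logarithms have the same domain and that
$$0\le W\le W_a\le80a,\qquad \|S^{-\theta}P_k\|\le C\|T^{-\theta}P_k\|\le Ce^{\theta k}\quad(k\ge0).\tag{10}$$

*Step 3: normalization.* The operator $T_-$ in (1) is $S'=G^{-1}S$. It is a positive injective contraction for the equivalent inner product $\langle\cdot,G\cdot\rangle$. Hence $\|S'(S'+t)^{-1}\|\le C/(1+t)$. Since $S-S'=ES'$,
$$\log(S+\varepsilon)-\log(S'+\varepsilon)=\int_\varepsilon^\infty R(t)\,dt,\qquad R(t)=(S+t)^{-1}E\,S'(S'+t)^{-1}.\tag{11}$$

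For $t\ge1$, $\|R(t)\|\le Ca/t^2$. For $t=e^{-2k}\le1$, split $E=P_kE+(1-P_k)E$. Using $\|(S+t)^{-1}S^\theta\|\le t^{\theta-1}$, (10) and (9), we obtain
$$t\|R(t)\|\le Ce^{-\theta k}\|E\|+C\min\big(\|E\|,\,k^{-2}\|K_0^2E\|\big)\le\frac{Can}{(n+k)^2}.$$
Therefore
$$\int_0^{e^{-2k}}\|R(t)\|\,dt\le\frac{Can}{n+k}\qquad(k\ge0).\tag{12}$$
So $R=\int_0^\infty R(t)\,dt$ converges in norm, is compact, and satisfies $\|R\|\le Ca$. Letting $\varepsilon\downarrow0$ in (11) and using the spectral theorem, we find that $\log S'$ has the same domain as $\log S$, and
$$-\log S'=-\log T+W+R.$$

The same argument for the reflected weight $w(-\omega)$ treats $\log T_+$. Now apply (1). ∎

**Proof of Theorem 1, except the lower bound.** The weight $w_m$ satisfies (8) with $a=m$. Indeed,
$$(|\omega|-m)^2\le\omega^2-m^2\le\omega^2\qquad(|\omega|\ge m),$$
and $1-(1-y)_+^{(n-1)/2}\le ny$ for $y\ge0$.

By (3), $K_m=U^{-1}K_{w_m}U$ in each sector. Hence the domains of $K_m$ and $K_0$ agree there, and
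$$V=U^{-1}(K_{w_m}-K_0)U+U^{-1}[K_0,U].$$
Since $w_m$ is even, (5) gives
$$V=(W+R)-\Pi(W+R)\Pi+V_1,\qquad V_1\text{ compact},\quad\|V_1\|\le Cm^2/n.\tag{13}$$
Thus $\|V\|\le Cm$ uniformly over the sectors. Taking the direct sum completes the proof. ∎

In Sections 4–6, $m>0$ is fixed and $S,W,R$ refer to $w_m$. For an interval $I\subset[0,\infty)$ put $Q_I=[w_01_{-I}]$, so that $0\le Q_I\le T$.

## 4. Fixed angular momentum

In this section $n$ is fixed. By Lemma 4(b), $T_c\equiv T$ and $\tau_c^*\equiv\tau_c^{-1}$.

**Lemma 7.** If $T\le X\le bT$ for some $b$, then $\log(\tau_c^*X\tau_c)\equiv\tau_c^{-1}(\log X)\tau_c$.

*Proof.* Put $Y=\tau_c^*X\tau_c$ and $D=\tau_{-c}^*-\tau_c$. Then $D$ is compact. By Lemma 5, $z\mapsto T^{-z}DT^z$ is bounded and analytic for $|\operatorname{Re}z|<1/8$. Its image in the Calkin algebra vanishes on the imaginary axis, and hence everywhere. So $T^{-\theta}DT^\theta$ is compact.

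By Heinz's inequality and Lemma 5, the norms $\|X^\theta F\|$, $\|Y^\theta F\|$ and $\|T^\theta F\|$ are equivalent. Thus the three logarithms have a common domain, and $Z=X^{-\theta}DY^\theta$ is compact. Since $X\tau_c-\tau_cY=DY=X^\theta ZY^{1-\theta}$,
$$\log(X+\varepsilon)\tau_c-\tau_c\log(Y+\varepsilon)=\int_\varepsilon^\infty\frac{t^{1-\theta}X^\theta}{X+t}\;Z\;\frac{t^\theta Y^{1-\theta}}{Y+t}\,\frac{dt}t .$$

For $0<s<1$, the integral $\int_0^\infty\big(t^{1-s}x^s/(x+t)\big)^2dt/t$ is finite and independent of $x>0$. By Cauchy–Schwarz and the spectral theorem, the right side converges weakly as $\varepsilon\downarrow0$, and the limit has norm at most $C\|Z\|$.

If $Z$ is replaced by $1_{X>\eta}Z1_{Y>\eta}$, the integral converges in norm and is compact. These truncations tend to $Z$ in norm as $\eta\downarrow0$. So the limit for $Z$ is compact too. The uniform bound also shows that $\tau_c$ maps $\operatorname{dom}\log T$ into itself, and the same holds for $\tau_{-c}$. ∎

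**Lemma 8.** $W_c\equiv\pi c(1+\partial^2)(1-T)$.

*Proof.* First we show that $W_cT$ is compact. The operator $\log(T+\varepsilon)-\log(T_c+\varepsilon)$ is compact. For $X=T$ or $X=T_c$, the operator
$$\big(\log(X+\varepsilon)-\log X\big)T=\big(X^\theta\log(1+\varepsilon/X)\big)(X^{-\theta}T^\theta)T^{1-\theta}$$
tends to zero in norm as $\varepsilon\downarrow0$. This proves the claim.

Next, $K_0=\Pi(\log T)\Pi-\log T$ and $\Pi\tau_c\Pi=\tau_{-c}$. So (7) and Lemma 7 give
$$W_c-\Pi W_{-c}\Pi\equiv\pi c(1+\partial^2).$$
Multiply on the right by $1-T=\Pi T\Pi$, and use the compactness of $W_{\pm c}T$. ∎

**Lemma 9.** If $I\subset(0,\infty)$ is a compact interval and $b>0$, then $\log(T+bQ_I)\equiv\log T$.

*Proof.* We first show that, for $F\in\operatorname{dom}K_0$,
$$\langle F,Q_IF\rangle\le\eta(k)\big(\|T^{1/2}F\|^2+\|T^{1/2}(K_0-k)F\|^2\big),\qquad\lim_{k\to+\infty}\eta(k)=0.\tag{14}$$
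It suffices to take $F\in\mathcal D$. Substitute $y=2\sqrt x$ and $u(y)=x^{n/2-1/4}F(-x)$. Then $\|T^{1/2}F\|=\|u\|_{L^2(0,\infty)}$, and $(K_0-k)F$ corresponds to $-\pi h$, where
$$h=u''+\frac k\pi u+\Big(\frac{y^2}4-\frac{(n-\frac12)(n-\frac32)}{y^2}\Big)u .$$
Let $I'$ be the image of $I$, and let $J\supset I'$ be a compact interval in $(0,\infty)$. Variation of constants gives a solution of $u_0''+(k/\pi)u_0=0$ with
$$\|u-u_0\|_{L^2(J)}\le C_Jk^{-1/2}(\|u\|+\|h\|).$$
For large $k$, periodicity gives $\|u_0\|^2_{L^2(I')}\le4|I'||J|^{-1}\|u_0\|^2_{L^2(J)}$. Letting $k\to\infty$ and then $|J|\to\infty$ proves (14).

Now put $X=T+bQ_I$. The operator $\log(X+\varepsilon)-\log(T+\varepsilon)$ is compact. By the resolvent formula and convexity of the inverse, the remaining part of $\log X-\log T$ lies between $0$ and $bZ_\varepsilon$, where
$$Z_\varepsilon=\int_0^\varepsilon(T+t)^{-1}Q_I(T+t)^{-1}dt .$$
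It remains to show that $\|Z_\varepsilon\|\to0$. Since $Z_\varepsilon\ge0$, we may treat the ranges of $P_0$ and $1-P_0$ separately.

On the first, $T\ge1/2$, so $\langle F,Z_\varepsilon F\rangle\le4\varepsilon\|F\|^2$. On the second, apply (14) to $(T+t)^{-1}F$ with $k=-\log t$. For $s\ge0$ and $x=(1+e^s)^{-1}$,
$$\int_0^\infty\frac{x\,(1+(s+\log t)^2)}{(x+t)^2}\,dt\le C,$$
as one sees by scaling $t$ by $x$ and using $|s+\log x|\le\log2$. Hence $\langle F,Z_\varepsilon F\rangle\le C\sup_{k\ge-\log\varepsilon}\eta(k)\,\|F\|^2$. ∎

**Proof of Theorem 2(a).** Fix $0<c<m$ and $\varepsilon>0$. The weight of $S$ at $\omega=-(x+c)$ is $((x+c)^2-m^2)_+^{(n-1)/2}$ for $x>0$. It vanishes for $x<m-c$ and is asymptotic to $x^{n-1}$ at infinity. So there are $b>0$ and a compact interval $I\subset(0,\infty)$ with
$$S\le e^{\varepsilon}\,\tau_c^*(T+bQ_I)\tau_c .$$
Take logarithms and apply Lemmas 7 and 9. Together with (10), this gives
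$$W_c-\varepsilon\le W\le W_m$$
in the Calkin algebra. Let $\varepsilon\downarrow0$ and $c\uparrow m$. By Lemma 8, $W\equiv\pi m(1+\partial^2)(1-T)$.

Since $R$ is compact, (13) and (6) give
$$V\equiv\pi m(1+\partial^2)(1-2T)\equiv\pi m(1-r^2)\tanh(K_0/2).$$
Finally, $\mathcal E_\ell$ is a finite sum of such sectors. ∎

## 5. Large angular momentum

**Lemma 10.** If $n,k\to\infty$ and $k/n^2\to0$, then $\|WP_k\|\to0$.

*Proof.* Fix $0<c<m$, and put $b=m^2/(2c)$ and $I=[0,b]$. For $x\ge b$ we have $(x+c)^2-m^2\ge x^2$. Therefore
$$S\ge\tau_c^*(T-Q_I)\tau_c.\tag{15}$$

Let $F\in\mathcal D$ and $\psi(x)=F(-x)$. Then $(AF)(-x)=-x\psi-x^{1-n}(x^n\psi')'$. Choose a smooth, compactly supported $\zeta$ with $0\le\zeta\le1$ and $\zeta=1$ on $I$. Integration by parts on $(0,\infty)$ gives
$$\int|(\zeta\psi)'|^2x^n=\operatorname{Re}\int\zeta^2\,\overline\psi\,(AF)(-x)\,x^{n-1}+\int(\zeta^2+\zeta'^2)|\psi|^2x^n .$$
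By Hardy's inequality, the left side is at least $\frac{(n-1)^2}{4b}\langle F,Q_IF\rangle$. Hence, for all $F\in\operatorname{dom}K_0$,
$$\langle F,Q_IF\rangle\le C_cn^{-2}\|T^{1/2}F\|\big(\|T^{1/2}K_0F\|+\|T^{1/2}F\|\big).\tag{16}$$

We bound the form $Q_I$ on three spectral subspaces of $K_0$.

* On $K_0\le0$, it is at most $C_cn^{-2}T$, by Lemma 4(a) and $T\ge1/2$.
* On $0<K_0\le2k$, it is at most $C_ckn^{-2}T$, by (16).
* On $K_0>2k$, it is at most $e^{-2k}$, because $Q_I\le T$.

Since $Q_I\ge0$, it follows that $Q_I\le\eta T+3e^{-2k}$, with $\eta=C_ck/n^2\to0$. Put $\varepsilon=3e^{2c-2k}$. Then (15) gives $S+\varepsilon\ge(1-\eta)T_c$. Taking logarithms and using Lemma 5,
$$0\le W\le80c-\log(1-\eta)+\log(1+\varepsilon S^{-1}).$$
By $\log(1+y)\le Cy^{2\theta}$ and (10), the compression of the last term by $P_k$ has norm at most $C\varepsilon^{2\theta}e^{2\theta k}\to0$. Thus $\limsup\|P_kWP_k\|\le80c$. Since $c$ is arbitrary and $\|WP_k\|^2\le\|W\|\,\|P_kWP_k\|$, the lemma follows. ∎

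**Proof of Theorem 2(b).** The operator $K_{w_m}$ commutes with $S'$, and $\|EK_{w_m}\|\le C$ by (9) and Proposition 6. So (11) gives $\|R(t)K_{w_m}\|\le C/(t(1+t))$. Consequently, for $k\ge1$,
$$\Big\|\int_{e^{-2k}}^\infty R(t)\,dt\;K_0\Big\|\le Ck .$$
Combining this with (12), for $k=\sqrt{n\lambda_1}$, gives
$$\|R\,1_{[\lambda_1,\infty)}(|K_0|)\|\le C(k/\lambda_1+n/k)\le C\sqrt{n/\lambda_1}\to0 .$$
Also $\|WP_{\lambda_2}\|\to0$ by Lemma 10. Since $\Pi$ commutes with $|K_0|$, (13) completes the proof. ∎

## 6. The generator is not pseudodifferential

Fix $\chi\in C_c^\infty(0,1)$ with $\int|\chi|^2r^{d-1}dr=1$. For $\lambda\ge1$ and a normalized spherical harmonic $Y_\ell$, put
$$g=\chi(r)e^{i\lambda r}Y_\ell(x/r),\qquad h(\lambda,\ell)=\lambda\,\langle g,(M_m-M_0)g\rangle_{L^2}.$$
By Section 2, $h$ does not depend on the choice of $Y_\ell$. Constants in this section may depend on $\chi$.

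**Proposition 11.** The function $h$ is bounded. As $\lambda\to\infty$,
$$h(\lambda,\ell)\longrightarrow\begin{cases}\pi m\displaystyle\int(1-r^2)|\chi|^2r^{d-1}dr,&\ell\text{ fixed},\\[4pt]0,&\ell/\sqrt\lambda\to\infty\text{ and }\ell/\lambda\to0.\end{cases}\tag{17}$$

This proves the dependence on mass and angular momentum suggested by the numerics in [9]. The first limit corresponds to $M_m\approx M_0(1+m/|\xi|)$ at large frequency $\xi$, which agrees with the formal expansion for $d=1$ in [12].

*Proof.* Integrating by parts in $r$ gives $\|g\|_{H^{-1}}\le C\lambda^{-1}\|\chi\|_{C^1}$. By interpolation and the equivalence of $q^0$ and $q^1$,
$$\|(0,g)\|\le C\lambda^{-1/2}\|\chi\|_{C^1}.\tag{18}$$
This is uniform in $\ell$ and in amplitudes $\chi$ with a fixed support.

Put $\Phi=(0,\sqrt\lambda\,g)$ and $\Sigma=\tanh(K_0/2)$. The operator $\Sigma$ represents the form $q_+^0-q_-^0$, whose value on $(f_1,g_1),(f_2,g_2)$ is $2i(\langle f_1,g_2\rangle_{L^2}-\langle g_1,f_2\rangle_{L^2})$. Hence
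$$2h=\langle\Phi,\Sigma V\Phi\rangle,\tag{19}$$
and $h$ is bounded.

Suppose now that $\ell=o(\lambda)$. By (2), $\|K_0\Phi\|\le C\lambda$, and the vectors $\Psi=(i\lambda^{-1/2}M_0^{-1}g,0)$ are bounded in $\mathcal E$. The function $L_0M_0^{-1}g-\lambda^2g$ has the same form as $g$, with an amplitude whose $C^1$ norm is $O(\lambda+\ell^2)=o(\lambda^2)$. By (18), $\Phi-\lambda^{-1}K_0\Psi\to0$. These facts imply
$$\Phi-1_{[\lambda_1,\lambda_2]}(|K_0|)\Phi\to0\qquad\text{whenever }\lambda_1/\lambda\to0,\ \lambda_2/\lambda\to\infty.\tag{20}$$
Taking $\lambda_1=\sqrt{\ell\lambda}$ and $\lambda_2=\ell\sqrt\lambda$, the second limit in (17) follows from Theorem 2(b).

Now fix $\ell$. By (20), $\Phi\to0$ weakly and $\Sigma^2\Phi-\Phi\to0$ in norm. Differentiating $\tau_c^{-1}T\tau_c\equiv T$ at $c=0$ shows that $[T,\partial]$ is compact. So (6) and Theorem 2(a) give $\Sigma V\equiv\pi m\Sigma^2(1-r^2)$. Therefore
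$$2h=\pi m\langle\Phi,(1-r^2)\Phi\rangle+o(1).$$
By (18) again,
$$\|\mu_0^{-1/2}(\lambda-\mu_0)g\|_{L^2}\le\lambda^{-1}\|\mu_0^{-1/2}(\lambda^2+\nabla^2)g\|_{L^2}=O(\lambda^{-1/2}).$$
For smooth radial $\beta$ it follows that
$$\langle\Phi,\beta\Phi\rangle=2\lambda\langle g,\mu_0^{-1}\beta g\rangle_{L^2}\to2\int\beta|\chi|^2r^{d-1}dr.\tag{21}$$
This proves the first limit. ∎

**The lower bound in Theorem 1.** For fixed $\ell$, (21) gives $\|\Phi\|^2\to2$. By (17) and (19), $\|V\|\ge\pi m\int(1-r^2)|\chi|^2r^{d-1}dr$. Concentrating $\chi$ near $r=0$ gives $\|V\|\ge\pi m$. ∎

**Proof of Theorem 3.** If $M_m$ were a multiplication operator, $h(\lambda,0)/\lambda$ would be independent of $\lambda$. This contradicts (17).

Suppose that $M_m$ is pseudodifferential of order $\nu$ and type $(\rho,\delta)$ on an open set $\Omega$. We may assume that $\nu\ge0$ and that $\Omega$ is a ball away from the origin. Let $\mathcal K(x,y)$ be the Schwartz kernel of $M_m-M_0$, which is rotation invariant. Write $s=x\cdot y/(|x||y|)$.

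Choose $\chi$ with small support, and choose $\zeta\in C^\infty[-1,1]$ supported near $1$ with $\zeta(1)=1$. We can arrange that each point in the support of
$$\mathcal K_1(x,y)=\overline{\chi(|x|)}\,\chi(|y|)\,\zeta(s)\,\mathcal K(x,y)$$
lies in a rotated copy of $\Omega\times\Omega$.

The function $1-s$ vanishes to second order on the diagonal. Each factor $x_j-y_j$ lowers the order of a pseudodifferential kernel by $\rho$, and each derivative raises it by at most one. Hence, for nonnegative integers $k,p$,
$$(1-s)^k\mathcal K_1\in C_c^p\qquad\text{if }p<2\rho k-\nu-d.\tag{22}$$

Let
$$Z_\ell(s)={}_2F_1\big(-\ell,\ \ell+d-2;\ \tfrac{d-1}2;\ \tfrac{1-s}2\big)$$
be the zonal polynomial, normalized by $Z_\ell(1)=1$. Define the distributional pairing
$$\tilde h(\lambda,\ell)=\frac\lambda{|S^{d-1}|}\iint\mathcal K_1(x,y)Z_\ell(s)e^{i\lambda(|y|-|x|)}\,dx\,dy .$$
By the addition theorem, the same expression without $\zeta$ equals $h(\lambda,\ell)$.

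Expand $\zeta=\sum_j\zeta_jZ_j$, where $\sum|\zeta_j|<\infty$ and $\sum\zeta_j=1$. The product $Z_jZ_\ell$ is a convex combination of the $Z_{\ell'}$ with $|\ell'-\ell|\le j$. Indeed, it is a positive definite zonal function equal to $1$ at $s=1$, and orthogonality restricts the degrees. Since $h$ is bounded, dominated convergence shows that $\tilde h$ has the same two limits (17) as $h$.

Fix $\frac12<\sigma<\rho$, and choose integers $k,p$ with
$$1+2\sigma k<p<2\rho k-\nu-d .$$
The coefficient of $(1-s)^i$ in $Z_\ell$ is a polynomial $c_i(\ell)$ of degree $2i$. Since $|Z_\ell|\le1$ on $[-1,1]$, Taylor's theorem and Markov's polynomial inequality give
$$Z_\ell(s)=\sum_{i<k}c_i(\ell)(1-s)^i+(1-s)^ke_\ell(s),\qquad|e_\ell|\le\ell^{2k}.$$
The function $e_\ell(s)$ does not depend on $|y|$. By (22), we may integrate the remainder term by parts $p$ times in $|y|$. Thus
$$\tilde h(\lambda,\ell)=\mathcal Q_\lambda(\ell)+O(\lambda^{1-p}\ell^{2k}),$$
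where $\mathcal Q_\lambda$ is a polynomial of degree less than $2k$.

Take $\ell_j=j\lfloor\lambda^\sigma\rfloor$ for $0\le j\le2k$. The remainders tend to zero, and a difference of order $2k$ annihilates $\mathcal Q_\lambda$. Therefore
$$\sum_{j=0}^{2k}(-1)^j\binom{2k}j\tilde h(\lambda,\ell_j)\to0 .$$
By (17), the terms with $j\ge1$ tend to zero, while the term with $j=0$ has a strictly positive limit. This is a contradiction. ∎

## 7. The Dirac field

Let $d=3$. Let $T_\pm$ be the compressions to $L^2(B,\mathbb C^4)$ of the positive and negative spectral projections of the Dirac Hamiltonian $\alpha\cdot p+\beta m$. The vacuum is the quasifree state with this covariance. Its modular generator on Cauchy data is therefore $K_m^D=\log T_+-\log T_-$ (see [15]). In this notation, the result of La Piana and Morsella [3] reads
$$K_0^D=-i\pi\big((1-r^2)\,\alpha\cdot\nabla-\alpha\cdot x\big).$$

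**Theorem 12.** For $0<m\le m_0$, we have $\operatorname{dom}K_m^D=\operatorname{dom}K_0^D$ and $\|K_m^D-K_0^D\|\le C(m_0)\,m$.

*Proof.* In the standard representation, half of the partial waves have the form
$$\hat\psi(p)=\big(\gamma(|p|^2)\mathcal Y(p),\ \varphi(|p|^2)(\sigma\cdot p)\mathcal Y(p)\big),$$
where $\mathcal Y$ is a normalized solid spinor harmonic of degree $\ell$ and total angular momentum $\ell+\frac12$. The other half arise by exchanging the two components. This replaces $m$ by $-m$, so we allow either sign of $m$.

The Hamiltonian acts on $(\gamma,|p|\varphi)$ as $\begin{pmatrix}m&|p|\\|p|&-m\end{pmatrix}$. Its eigenvector for the eigenvalue $\omega$ is $(\omega+m,|p|)$. Put $n=2\ell+3$ and
$$F_m(\omega)=\gamma(\omega^2-m^2)+(\omega-m)\varphi(\omega^2-m^2),$$
so that $F_m=(1-m\Gamma)UF_0$. Projecting onto the eigenvectors gives
$$\langle\psi,T_\pm\psi\rangle=\frac12\int_{\pm\omega>|m|}|F_m|^2\,|\omega+m|^{n/2}|\omega-m|^{n/2-1}d\omega .$$
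For $m=0$ this identifies the partial wave with $\mathcal P_n$, and $K_0^D$ with the operator (4).

Translate $F_m$ by $c=m/(n-1)$. The weight becomes
$$w=|\omega+m-c|^{n/2}\,|\omega-m-c|^{n/2-1}\,1_{|\omega-c|>|m|},$$
and its gap still contains $0$. The choice of $c$ gives
$$\tfrac n2(m-c)-(\tfrac n2-1)(m+c)=0.$$
So $w\le w_0$ by the weighted arithmetic–geometric mean inequality.

Put $a=3|m|$. Since $|\pm m-c|\le a/2$, we have $w\ge(|\omega|-a)_+^{n-1}$. The inequality $\log(1+y)\ge y-y^2$, valid for $|y|\le\frac12$, gives $\log(w/w_0)\ge-na^2/\omega^2$ for $|\omega|\ge a$. For $|\omega|<a$ the last condition in (8) is trivial. Thus (8) holds.

It follows that $K_m^D=X^{-1}K_wX$ with $X=\tau_c(1-m\Gamma)U$. Since $\Gamma^2=0$, the operators $X^{\pm1}$ are bounded uniformly in $n$. The operators $\omega\Gamma$ and $\Gamma\omega$ are the two parity projections. Writing $A=(1+\partial^2)\omega+(n-2)\partial$ for $A\Gamma$, and using (4) for $\Gamma A$, we get $\|[K_0,\Gamma]\|\le C$ from Lemma 4. With (5) and (7), this shows that $X^{\pm1}$ preserve $\operatorname{dom}K_0$ and that $\|[K_0,X]\|\le C|m|$. Proposition 6 now gives the claim uniformly over all partial waves. ∎
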